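\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\def\QQ{\mathbf Q}\def\RR{\mathbf R}\def\ZZ{\mathbf Z}\def\KK{\mathbf K}
\def\GG{\mathbf G}\def\g{\mathfrak g}\def\CC{\mathcal C}\def\EE{\mathbb E}
\def\Ga{\Gamma}\def\eps{\varepsilon}\def\paut{p_{\rm a}}
\DeclareMathOperator{\Aut}{Aut}\DeclareMathOperator{\Aff}{Aff}
\DeclareMathOperator{\End}{End}\DeclareMathOperator{\tr}{tr}
\newcommand{\step}[1]{\medskip\noindent$\bullet$ {\it #1 step.}}

\begin{document}
\title[Explicit spectral gaps for solenoids]{Explicit uniform spectral gaps for groups of affine transformations of solenoids}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a solenoid of dimension $d$ and $\Ga$ a group of affine transformations of $X$ generated by a finite set $S$. Bekka and Francini determined when $\Ga\curvearrowright X$ has a spectral gap. We show that, when it does, the Kazhdan constant of $S$ is at least $\exp(-C\sqrt d\log d)$ for an absolute constant $C$. If the semisimple part of the Zariski closure of the linear part of $\Ga$ is split over $\RR$, the bound improves to $d^{-C}$, which is optimal up to the value of $C$. Both results come from new bounds for the uniform non-amenability of subgroups of $GL_d(\QQ)$.
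\end{abstract}
\maketitle

\section{Introduction}
Let $X$ be a \textbf{solenoid}: a compact connected abelian group of finite dimension $d$. Its closed connected subgroups are called subsolenoids. The group $\Aff(X)=\Aut(X)\ltimes X$ preserves the Haar probability measure $\mu$, so it has a Koopman representation $\pi_X$ on the space $L^2_0(X,\mu)$ of functions with integral zero. Through the projection $\paut:\Aff(X)\to\Aut(X)$ and duality, it also acts linearly on $\widehat X\otimes\QQ\cong\QQ^d$. The \textbf{Kazhdan constant} of a finite set $S\subset\Aff(X)$ is
$$\kappa(S)=\inf\Big\{\max_{s\in S}\|\pi_X(s)f-f\|\ :\ f\in L^2_0(X,\mu),\ \|f\|=1\Big\}.$$
The action of a countable group $\Ga\subset\Aff(X)$ has a \textbf{spectral gap} if $\kappa(S)>0$ for some finite $S\subset \Ga$.

Bekka and Francini \cite{BF} proved that there is no spectral gap exactly when $\Ga$ has virtually solvable image in $\Aff(X/Y)$ for some proper $\paut(\Ga)$-invariant subsolenoid $Y$. Tori and nilmanifolds were treated earlier in \cite{BG1}, and $S$-adic nilmanifolds later in \cite{BG2}. The criterion of \cite{BF} is obtained from invariant means and does not say how large the gap is. Our main result gives a bound in which neither $X$, nor $\Ga$, nor $S$ appears.

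\begin{theorem}\label{T1}
There is an absolute constant $C$ with the following property. Let $X$ be a solenoid of dimension $d\geq2$, let $\Ga\subset\Aff(X)$ be a countable group, and set
$$\eps_d=\exp(-C\sqrt d\,\log d).$$
The following are equivalent:
\begin{itemize}
\item[(i)] $\Ga\curvearrowright(X,\mu)$ has no spectral gap.
\item[(ii)] $\kappa(S)<\eps_d$ for every finite subset $S$ of $\Ga$.
\item[(iii)] There is a proper $\paut(\Ga)$-invariant subsolenoid $Y$ such that $\paut(\Ga)$ has virtually abelian image in $\Aut(X/Y)$.
\end{itemize}
If $\Ga$ is generated by a finite set $S$, they are also equivalent to:
\begin{itemize}
\item[(iv)] $\kappa(S)<\eps_d$.
\end{itemize}
\end{theorem}

In \cite{BF}, the virtually abelian form (iii) is obtained for finitely generated groups and for $a$-adic solenoids. Taking $f=\mathbf 1_A-\mu(A)$ in (iv) gives a uniform version of strong ergodicity.

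\begin{corollary}
If $\Ga=\langle S\rangle$, with $S$ finite, does not satisfy {\rm(iii)}, then $\max_{s\in S}\mu(sA\triangle A)\geq\eps_d^2\,\mu(A)(1-\mu(A))$ for every measurable $A\subset X$.
\end{corollary}

Call a subgroup of $GL_d(\QQ)$ \textbf{split} if the Lie algebra of its Zariski closure, modulo its radical, is split over $\RR$. Examples are the Zariski dense subgroups of $GL_d$, $SL_d$ and $Sp_d$. For such groups the bound is polynomial.

\begin{theorem}\label{T2}
If $\Ga$ is finitely generated and its image in $GL(\widehat X\otimes\QQ)$ is split, then the equivalence of {\rm(i)}, {\rm(iii)} and {\rm(iv)} holds with $\eps_d=d^{-C}$, for an absolute constant $C$.
\end{theorem}

\begin{remark}\label{R1}
Theorem~\ref{T2} is optimal up to the value of $C$. On $\RR^d/\ZZ^d$, let $S$ consist of the cyclic permutation of the coordinates and the map which adds $x_1$ to $x_d$. Then $\langle S\rangle\supset SL_d(\ZZ)$, so there is a spectral gap. The function $\sum_k\sin(\pi k/d)e^{2\pi ix_k}$ shows that $\kappa(S)\leq\pi/d$.
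\end{remark}

Both theorems are deduced from a statement about linear groups. We write $S^k$ for the set of products of at most $k$ elements of $S\cup S^{-1}$.

\begin{theorem}\label{T3}
Let $\Ga\subset GL_d(\QQ)$ be generated by a finite set $S$, and assume that $\Ga$ is not virtually solvable. Then every probability measure $m$ on $\Ga$ satisfies
$$\max_{s\in S}\|sm-m\|_1\geq\exp(-C\sqrt d\,\log d).$$
If $\Ga$ is split, the right-hand side can be replaced by $d^{-C}$. Here $C$ is absolute.
\end{theorem}

Applied to uniform measures on the balls $S^n$, this gives $|S^n|\geq(1+\eta/2)^n$, where $\eta$ is the relevant lower bound.

That \emph{some} positive function of $d$ works in Theorem~\ref{T3}, even over arbitrary fields, is due to Breuillard \cite{Br1,Br2}. Becker and Breuillard \cite{BB} extended this to quasi-regular representations. Together with the elementary Proposition~\ref{P-frames}, Breuillard's theorem already yields Theorem~\ref{T1} with an unspecified $\eps_d$. What is new here is the dependence on $d$. The constants of \cite{Br2,BB} are effective, but to our knowledge no explicit bound has been worked out. The approach of Chen, Hurtado and Lee \cite[\S4]{CHL} to explicit bounds passes through an almost law, for whose length they indicate a bound of order $10^{10^d}$. Upper bounds for growth rates, decaying like a power of $d$, are given in \cite{SS}.

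\begin{remark}
One expects $\eps_d=d^{-C}$ for all groups. This is the analogue of a question of Breuillard on the height gap, recorded in \cite{CHL}. We do not prove it. For groups such as the Zariski dense subgroups of $SO(d-1,1)(\ZZ)$, we only obtain the bound of Theorem~\ref{T1}.
\end{remark}

The proof of Theorem~\ref{T3} has two parts. First, with polynomial losses, we reduce to a group of integer matrices whose generators barely move a point of a symmetric space. Second, we count the elements of small displacement. Integrality of traces shows that there are at most $d^{Cd}$ of them. An entropy estimate and a commutator argument show that their number grows roughly like $\exp(\log^2R/\log d)$ when the allowed displacement is multiplied by $R$. So $\log R$ is at most of order $\sqrt d\log d$.

Section 2 contains the reductions and the counting and entropy estimates. Section 3 proves the growth inequality and then Theorems~\ref{T3}, \ref{T1} and \ref{T2}.

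\section{Some preliminary results}
The letters $C,c$ denote positive absolute constants which may change at each occurrence. We write $a^g=g^{-1}ag$ and $[a,b]=a^{-1}b^{-1}ab$. Since $GL_d\subset GL_{d+1}$, it suffices to prove Theorem~\ref{T3} for large $d$, and we assume that $d$ is large in Subsections 2.2--3.2.

\subsection{Reduction to the regular representation}
A probability measure $m$ on a countable $\Ga$-set is \textbf{$(S,\eta)$-invariant} if $\|sm-m\|_1\leq\eta$ for all $s\in S$. It is then $(S^k,k\eta)$-invariant, and so are its images under equivariant maps. Every free $\Ga$-set maps equivariantly to $\Ga$. Hence such a measure on $\Ga$ yields one on each quotient of $\Ga$ and on each subgroup containing $S$.

\begin{proposition}\label{P-frames}
Let $\Ga=\langle S\rangle$ act linearly on $V=\QQ^d$, and let $m$ be an $(S,\eta)$-invariant probability measure on $V\setminus\{0\}$ with $\eta\leq1/(2d^4)$. There is an invariant subspace $W\neq0$ such that the image of $\Ga$ in $GL(W)$ carries an $(S,8d^4\eta)$-invariant probability measure.
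\end{proposition}
\begin{proof}
Take $W$ of least dimension among the nonzero invariant subspaces with $m(W)\geq\dim W/d$. The conditional measure $m_W$ is $(S,d\eta)$-invariant and gives mass at most $1-1/d$ to every proper invariant subspace of $W$.

Let $U$ be any proper subspace of $W$. The subspaces $\bigcap_{g\in S^j}gU$ decrease with $j$, so the one with $j=d$ is invariant. It is an intersection of at most $d$ of the $gU$, whence $1/d\leq d(1-m_W(U))+d^3\eta$. Thus $m_W(U)\leq1-1/(2d^2)$.

It follows that on average at most $2d^3$ independent samples of $m_W$ are needed to span $W$. So $k=4d^3$ samples span $W$ with probability at least $1/2$. The image of $\Ga$ acts freely on the spanning $k$-tuples, and $m_W^{\otimes k}$ conditioned on this set is $(S,2kd\eta)$-invariant.
\end{proof}

\subsection{Reduction to a simple group}
Let $\g$ be a simple Lie algebra over $\QQ$ which embeds in $\mathfrak{gl}_d(\QQ)$, and $N=\dim\g\leq d^2$. Let $\GG=\Aut(\g)^0$, with simply connected cover $\widetilde\GG$. The image $G^+$ of $\widetilde\GG(\QQ)$ in $\GG(\QQ)$ is a normal subgroup with abelian quotient. A subset of $\GG(\QQ)$ will be called \textbf{dense} if it generates a Zariski dense subgroup of $\GG$.

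\begin{lemma}\label{L-conj}
Let $S$ be dense and $r,f\in\GG(\QQ)\setminus\{1\}$. Then $\{r^g:g\in S^{3N^2}\}$ is dense, and $[f,r^g]\neq1$ for some $g\in S^{N^2}$.
\end{lemma}
\begin{proof}
Let $H_j$ be the Zariski closure of $\langle r^g:g\in S^j\rangle$, so that $H_j^s\subset H_{j+1}$ for $s\in S^1$. If $H_j$ is finite, then $H_{j+1}\neq H_j$, because $\GG$ has no nontrivial finite normal subgroup. Finite subgroups of $GL_N(\QQ)$ have order at most $3^{N^2}$, so $H_{2N^2}$ is infinite. From then on the Lie algebra of $H_j$ grows strictly until it is an ideal, that is, all of $\g$. This proves the first claim.

The linear span of $\{r^g:g\in S^j\}$ in $\End(\g)$ is stationary from $j=N^2$ on. An element commuting with it centralizes $\GG$, so is trivial.
\end{proof}

\begin{proposition}\label{P-simple}
Let $\Ga$ and $S$ be as in Theorem~\ref{T3}, and let $\Ga$ carry an $(S,\eta)$-invariant probability measure. There are $\g$ as above and a finite dense set $T\subset G^+$ such that $\langle T\rangle$ carries a $(T,d^C\eta)$-invariant probability measure. If $\Ga$ is split, then $\g\otimes\RR$ is split.
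\end{proposition}
\begin{proof}
Let $\mathfrak h$ be the Lie algebra of the Zariski closure of $\Ga$, and $\g$ a simple ideal of $\mathfrak h/\mathrm{rad}\,\mathfrak h$. By Levi's theorem, $\g$ embeds in $\mathfrak{gl}_d(\QQ)$. The stabilizer of $\g$ in $\Ga$ has index at most $d^2$. Moreover $\GG(\QQ)$ has index at most $6N$ in $\Aut(\g)(\QQ)$: an automorphism acts on the centroid, a number field of degree at most $N$, and a connected Dynkin diagram has at most $6$ automorphisms.

So a subgroup of index at most $6d^4$ maps to $\GG(\QQ)$ with dense image. By Schreier's lemma it is generated by elements of $S^{12d^4}$. Two of their images have a nontrivial commutator $r\in G^+$. Take for $T$ the set of conjugates of $r$ given by Lemma~\ref{L-conj}.
\end{proof}

\subsection{From almost invariant measures to small displacement}
Let $E=\mathrm{Sym}^2(\g\otimes\RR)$, so that $\dim E\leq d^4$, and let $\theta$ be the representation of $\GG(\RR)$ on $E$. The positive definite elements of $E$ form a complete CAT(0) symmetric space $\mathcal X$. A point $x\in\mathcal X$ is a Euclidean structure on $\g\otimes\RR$. In an orthonormal basis for $x$, the space $E$ consists of the symmetric matrices with the Hilbert--Schmidt norm, $x=1$, and $\theta(g)y=gyg^t$. Put
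$$|g|_x=\mathrm{dist}(x,gx)=\|\log gg^t\|,\qquad b(g)=\theta(g)x-x .$$
Then $b(gh)=b(g)+\theta(g)b(h)$. Let $\theta_0(g)$ be the image under $\theta$ of the orthogonal part in the polar decomposition of $g$. It is orthogonal, and $\theta_0(g^{-1})=\theta_0(g)^{-1}$. When $|g|_x\leq1$, we have
$$\tfrac12|g|_x\leq\|b(g)\|\leq2|g|_x,\quad\|b(g)-\log gg^t\|\leq|g|_x^2,\quad\|\theta(g)-\theta_0(g)\|\leq2|g|_x .$$

The idea of selecting one good place by the product formula, used in the next proof, comes from \cite{Br1,BB}. The circumcentre argument at its end is a version of an inequality in \cite{BrF}.

\begin{proposition}\label{P-displ}
Let $T\subset\GG(\QQ)$ be finite and dense. Assume that $\langle T\rangle$ carries a $(T,\eta)$-invariant probability measure $m$ with $0<\eta\leq d^{-C}$. Then $\langle T\rangle$ preserves a lattice in $\g$, and there is $x\in\mathcal X$ with $|s|_x\leq d^C\sqrt\eta$ for all $s\in T$.
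\end{proposition}
\begin{proof}
Let $\g_1$ be a simple ideal of $\g\otimes\overline\QQ$. We use the strong Tits alternative \cite[Theorem 1.1]{Br1}: if a finite set $F\subset GL_n(\overline\QQ)$ generates a group which is not virtually solvable, then $F^k$ contains free generators of a free group of rank two, with $k$ depending only on $n$. For $n\leq248$ this bounds $\eta$ below by an absolute constant. So $\g_1$ is not exceptional.

Hence $\g_1$ is the Lie algebra of $G=SL(V)$, $SO(V)$ or $Sp(V)$, with $3\leq n=\dim V\leq d^2$. Lift the image of $T^1$ to a finite symmetric set $\widetilde T\subset G(\KK)$ containing $1$, where $\KK$ is a large Galois number field. Let $z_0\in V$ be a highest weight vector, and let $U$ be the span of the $z\otimes z$ with $z\in Gz_0$. The modules $V$ and $U$ are absolutely irreducible, and $G$ acts trivially on the space of symmetric tensors modulo $U$. The image $m'$ of $m$ on the orbit of the line $[z_0]$ is $(\widetilde T,\eta)$-invariant.

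For a place $v$ of $\KK$, let $|\cdot|_v$ extend the usual absolute value of $\QQ_v$, and let $n_v=[\KK_v:\QQ_v]/[\KK:\QQ]$. Set
$$h_v=\lim_k\frac1k\log\max_{w\in\widetilde T^k}\|w\|_v\geq0,\qquad h=\sum_vn_vh_v .$$
The first three steps show that $h\leq d^C\eta$. We may assume $h>0$.

\step{First} We choose a place. For $Y\in\{V,U\}$, pick $b_j\in\widetilde T^{n^4}$ forming a basis of $\End(Y)$, and let $D_Y=\det(\tr_Y b_ib_j)\in\KK^*$. Put $a_v=h_v+|\log|2|_v|$. All minors of these Gram matrices have $v$-adic size at most $\exp(d^Ca_v)$. So $\delta_v=\sum_Y(d^Ca_v-\log|D_Y|_v)$ is a sum of two nonnegative terms. By the product formula, $\sum_vn_v(a_v+\delta_v)\leq d^C(h+1)$. Hence there is $v$ with
$$h_v>0,\qquad a_v+\delta_v\leq d^C(1+1/h)\,h_v .$$
Fix an integer $L$ with $n^4\leq L\leq d^C(1+1/h)$, so large that $\lambda=e^{Lh_v}$ exceeds each of the factors of the form $\exp(d^C(a_v+\delta_v))$ which arise below.

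We work over a finite extension of $\KK_v$ containing the eigenvalues of all matrices in $G(\KK_v)$. Starting from a standard norm $\|\cdot\|_0$, define
$$\|z\|=\sup_k\max_{w\in\widetilde T^k}e^{-2kh_v}\|wz\|_0 .$$
Then $\|s\|\leq e^{2h_v}$ for $s\in\widetilde T$. Give $V\otimes V$ the projective tensor norm (its ultrametric version if $v$ is finite). Expanding $a\in\End(Y)$ in the basis $(b_j)$ by Cramer's rule, and then taking $a$ of rank one, we get
\begin{equation}\label{E-cond}
\|a\|\leq\lambda\max_j|\tr(ab_j)|,\qquad\|\varphi\|\,\|y\|\leq\lambda\max_j|\varphi(b_jy)|\quad(\varphi\in Y^*,\ y\in Y).
\end{equation}

\step{Second} Assume that $L\eta\leq d^{-C}$, with $C$ large. We find two linear forms whose product is small on $U$.

Some $w\in\widetilde T^{3L}$ has $\|w\|\geq\lambda^3$. By \eqref{E-cond}, some $g=wb_j\in\widetilde T^{4L}$ has $|\tr g|\geq\lambda^2$. So $g$ has an eigenvalue of size at least $\lambda$ and, since $\det g=1$, one of size at most $1$. Let $\ell_1,\ell_2\in V^*$ be corresponding left eigenvectors. The function
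$$\psi([z])=\log\frac{|\ell_1(z)|\,\|\ell_2\|}{|\ell_2(z)|\,\|\ell_1\|}$$
increases by at least $\log\lambda$ under $g$. Let $Z$ be the set where $\psi$ is defined and $|\psi|\leq7\log\lambda$. The sets $g^{15i}Z$ are disjoint, so $m'(Z)\leq1/I+60IL\eta$ for every integer $I\geq1$.

Take $I=4n^4$. Then the sets $b_j^{-1}Z$, for the basis of $\End(U)$, do not cover the support of $m'$. So there is $z\in Gz_0$ with
$$|\ell_1(b_jz)\ell_2(b_jz)|\leq\lambda^{-7}\|\ell_1\|\|\ell_2\|\|b_jz\|^2\quad\text{for all }j.$$
Put $q=\ell_1\otimes\ell_2+\ell_2\otimes\ell_1$. Applying \eqref{E-cond} to $q|_U$ and $z\otimes z$ gives $\|q|_U\|\leq\lambda^{-5}\|\ell_1\|\|\ell_2\|$.

\step{Third} We derive a contradiction. As $n\geq3$, there is $y\neq0$ killed by $\ell_1$ and $\ell_2$. For $y'\in V$ and $b_j$ in the basis of $\End(V)$, let $u=y\otimes b_j^{-1}y'+b_j^{-1}y'\otimes y$. Then $q(u)=0$ and $b_ju-u\in U$. Hence $|q(b_jy,y')|\leq\lambda\|q|_U\|\|y\|\|y'\|$. By \eqref{E-cond}, the bilinear form $q$ has norm $\|q\|\leq\lambda^{-3}\|\ell_1\|\|\ell_2\|$.

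On the other hand, for any $y_1,y_2\in V$, the number $\ell_1(y_1)\ell_2(y_2)$ is a root of
$$\xi^2-q(y_1,y_2)\,\xi+\tfrac14q(y_1,y_1)q(y_2,y_2).$$
So $\|\ell_1\|\|\ell_2\|\leq\lambda\|q\|$, which is absurd. Therefore $L\eta>d^{-C}$. As $\eta$ is small, this gives $h\leq d^C\eta$.

\step{Fourth} We conclude. The simple ideals of $\g\otimes\overline\QQ$ are at most $N$ Galois conjugates of $\g_1\subset\End(V)$. So, for every $p\leq\infty$, the joint spectral radius of $T^1$ on $\g\otimes\QQ_p$ is at most $e^{2Nh}$. As in the first step, there is a norm on $\g\otimes\QQ_p$ with $\|s\|\leq e^\delta$ for $s\in T^1$, where $\delta=d^C\eta<(\log2)/N$.

For $p<\infty$, the nonzero values of this ultrametric norm lie in at most $N$ classes modulo $p^\ZZ$. So there is $r>0$ with no value in $(r,rp^{1/N})$, and the closed ball of radius $r$ is an invariant $\ZZ_p$-lattice. As $T$ is integral at almost every $p$, it preserves a lattice in $\g$.

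For $p=\infty$, John's theorem gives $x_0\in\mathcal X$ with $|w|_{x_0}\leq d^C$ for all $w\in T^K$, where $K=\lceil1/\delta\rceil$. Let $x_k$ and $r_k$ be the circumcentre and circumradius of $T^kx_0$. For $s\in T$, both $x_{k+1}$ and $s^{-1}x_{k+1}$ are within $r_{k+1}$ of every point of $T^kx_0$. The CAT(0) inequality at their midpoint gives $r_k^2\leq r_{k+1}^2-\frac14|s|^2_{x_{k+1}}$. Summing over $k<K$, we find $k$ with $\max_{s\in T}|s|_{x_{k+1}}^2\leq4r_K^2/K\leq d^C\eta$.
\end{proof}

\subsection{Counting elements of small displacement}
From here to the end of Subsection~3.1, $\Delta\subset G^+$ is a dense subgroup preserving a lattice in $\g$. The sets
$$B_t(x)=\{g\in\Delta:|g|_x\leq t\}$$
are finite and symmetric. Let $t_*$ be the infimum of the $t$ for which some $B_t(x)$ is dense. For $t>t_*$, put
$$\beta(t)=\sup\{\log|B_t(x)|:\ x\in\mathcal X,\ B_t(x)\text{ is dense}\}.$$
The $\QQ$-span $\mathcal A$ of $\Delta$ in $\End(\g)$ is a simple algebra, so its trace form is nondegenerate. If $B_t(x)$ is dense, then $\mathcal A$ has a basis $(b_i)$ contained in $B_{N^2t}(x)$.

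\begin{lemma}\label{L-split}
We have $t_*>0$. If $\g\otimes\RR$ is split, then $t_*\geq d^{-C}$.
\end{lemma}
\begin{proof}
Let $a^*$ be the adjoint of $a$ for the Killing form, so that $g^*=g^{-1}$ on $\Delta$. The symmetric form $\tr(ab^*)$ on $\mathcal A\otimes\RR$ is nondegenerate; let $\iota$ be its negative index. If $\iota=0$, then $\Delta$ is bounded, hence finite. So $\iota\geq1$.

Suppose that $B_t(x)$ is dense and $t\leq N^{-2}$. The integer Gram matrix $(\tr b_ib_j^{-1})$ has norm at most $d^C$, and it is within $d^Ct$ of the positive semidefinite matrix $(\tr b_ib_j^t)$. So its $\iota$ negative eigenvalues have size at most $d^Ct$. As its determinant is a nonzero integer,
$$1\leq(d^Ct)^\iota\,d^{C\dim\mathcal A}.$$
This proves the first claim. In the split case, $\mathcal A\otimes\RR=\bigoplus_i\End(\mathfrak s_i)$, where the $\mathfrak s_i$ are the simple ideals of $\g\otimes\RR$. The Killing form of $\mathfrak s_i$ has signature $(p,q)$ with $p,q\geq(p+q)/3$, and contributes $2pq$ to $\iota$. Hence $\iota\geq\frac49\dim\mathcal A$.
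\end{proof}

The next lemma combines a congruence argument of Dobrowolski \cite{Do} with the polynomial method of Delsarte, Goethals and Seidel \cite{DGS}. For finite groups, bounds in terms of the set of character values go back to Blichfeldt.

\begin{lemma}\label{L-count}
If $t_*<t\leq d^{-C}$, then $\beta(t)\leq Cd\log d$.
\end{lemma}
\begin{proof}
Let $B=B_t(x)$ be dense and $g\in B_{2t}(x)$. For $0\leq j\leq8N^2$, the integers $\tr g^j$ and $\tr(g^jb_i)$ lie in $[-2N,2N]$.

Choose a prime $p\in(4N,8N)$. For $j\leq N$, the congruence $\tr g^{jp}\equiv\tr g^j\pmod p$ must be an equality. So $g^p$ and $g$ have the same spectrum, which therefore consists of roots of unity.

If $g$ is unipotent, then $j\mapsto\tr(g^jb_i)$ is a polynomial of degree less than $N$ taking at most $4N+1$ values at $8N^2$ points. So it is constant for every $i$, and $g=1$.

The embedding $\g\subset\mathfrak{gl}_d(\QQ)$ integrates to a representation of $\widetilde\GG$ over $\QQ$. For each $g\in B$, let $\tilde g\in GL_d(\QQ)$ be the image of a lift of $g$ to $\widetilde\GG(\QQ)$. Let $g,h\in B$. Every weight has a multiple in the root lattice, so the eigenvalues of $\tilde g^{-1}\tilde h$ are roots of unity. Its trace is thus an integer in $[-d,d]$. If the trace equals $d$, then $g^{-1}h$ is unipotent, so $g=h$. Hence the polynomials
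$$y\longmapsto\prod_{j=-d}^{d-1}\big(\tr(\tilde g^{-1}y)-j\big),\qquad g\in B,$$
on $M_d(\QQ)$ are linearly independent, and $|B|\leq(d^2+1)^{2d}$.
\end{proof}

\subsection{Entropy of a random walk with small steps}\label{SS-entropy}
Let $\tau=d^{-a}$, where $a\geq1$ is an absolute constant to be fixed in Subsection~3.1. Let $x\in\mathcal X$, $\sigma>0$ and $J\geq1$. Let $\nu$ be a finitely supported symmetric probability measure on $\Delta$ such that
\begin{equation}\label{E-walk}
\int\|b\|^2d\nu\leq\sigma^2,\qquad\Big\|\int b\,d\nu\Big\|\leq\sigma^2,\qquad|s|_x\leq J\sigma\ \text{ on }\operatorname{supp}\nu .
\end{equation}
Put $\xi(s)=\sigma^{-1}(b(s)-\int b\,d\nu)$. For operators $y$ on $E$, let $Py=\int\theta_0(s)\,y\,\theta_0(s)^t\,d\nu(s)$. The map $P$ is self-adjoint for the trace pairing. Define
$$\Sigma=\int\xi\xi^t\,d\nu,\qquad Q_n=\frac1n\sum_{i<n}P^i\Sigma .$$
These are positive semidefinite operators of trace at most $1$.

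\begin{lemma}\label{L-cov}
For even $n$, we have $\Sigma\leq2d^4(\tau+Q_n)$ and
$$\int\|\theta_0(s)Q_n\theta_0(s)^t-Q_n\|_{HS}^2\,d\nu(s)\leq2/n .$$
\end{lemma}
\begin{proof}
By convexity of the matrix inverse, $(\tau+P^{2i}\Sigma)^{-1}\leq P^i\big((\tau+P^i\Sigma)^{-1}\big)$. Hence
$$\tr\big(\Sigma(\tau+P^{2i}\Sigma)^{-1}\big)\leq\tr\big(P^i\Sigma\,(\tau+P^i\Sigma)^{-1}\big)\leq d^4 .$$
So $\Sigma\leq d^4(\tau+P^{2i}\Sigma)$, and we average over $i<n/2$. The integral in the statement equals $2\tr((Q_n-PQ_n)Q_n)=\frac2n\tr((\Sigma-P^n\Sigma)Q_n)\leq2/n$.
\end{proof}

Let $Z_n=s_1\cdots s_n$ be the random walk with step law $\nu$, and let $H$ denote Shannon entropy. Entropy increments are known to control harmonic functions; see \cite{BDKY,Oz}. We need a form of this principle which counts many directions at once.

\begin{lemma}\label{L-entropy}
Let $n_0\geq J^2$ and $R\geq\exp(C\log^3d)$ be powers of $2$, and assume $\sigma\leq(n_0R)^{-C}$. Suppose that $Q_{n_0}$ has $D\geq1$ eigenvalues which are at least $\sqrt\tau$. Then, for $n=n_0R$,
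$$H(Z_n)\geq cD\log R,\qquad\EE\|b(Z_n)\|^2\leq4\sigma^2n .$$
\end{lemma}
\begin{proof}
The martingale $M_n=\sum_{i\leq n}\theta_0(s_1)\cdots\theta_0(s_{i-1})\xi(s_i)$ has covariance $nQ_n$. For $n\leq n_0R$, the cocycle identity gives
\begin{equation}\label{E-approx}
\|\sigma^{-1}b(Z_n)-M_n\|\leq Cn^2J^2\sigma .
\end{equation}
This proves the second claim. The increments of $M_n$ are bounded by $3J$ and have conditional variance at most $1$. So the Burkholder--Rosenthal inequality in Hilbert space \cite{Pi} gives $\EE\|M_n\|^6\leq C(n^3+nJ^4)\leq Cn^3$ for $n\geq J^2$.

Let $K$ be the least power of $2$ above $\tau^{-8}$. Let $n\in[Kn_0,Rn_0]$ be a power of $2$, and put $n'=n/K$, $A=(\tau+Q_n)^{-1}$ and $\gamma_n=\tr(AQ_{n'})$. We claim that
\begin{equation}\label{E-incr}
H(Z_n)-H(Z_{n/2})\geq\gamma_n/8-C\tau .
\end{equation}
Let $l=kn'$ with $K/2<k\leq K$. The mutual information of $Z_{n'}$ and $Z_l$ is $I=H(Z_l)-H(Z_{l-n'})$. Put $\phi=\langle Ab(Z_{n'}),b(Z_l)\rangle/(2n\sigma^2)$, and define $\phi'$ in the same way with $Z_l$ replaced by an independent copy. The variational formula for relative entropy gives
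$$I\geq\EE\log(1+\phi+\phi^2)-\log\EE(1+\phi'+\phi'^2)\geq\EE\phi-\EE|\phi|^3-\EE\phi'-\EE\phi'^2,$$
since $\log(1+y+y^2)\geq y-|y|^3$ for all real $y$. By \eqref{E-approx} and the bound on $\sigma$, replacing $\sigma^{-1}b(Z_\cdot)$ by $M_\cdot$ changes the right-hand side by at most $K^{-2}$. After this replacement, and using $lQ_l\leq nQ_n\leq nA^{-1}$,
$$\EE\phi=\frac{\gamma_n}{2K},\qquad\EE\phi'=0,\qquad\EE\phi'^2\leq\frac{\gamma_n}{4K},\qquad\EE|\phi|^3\leq C\tau^{-3}K^{-3/2}.$$
Summing over $k$ proves \eqref{E-incr}.

It remains to bound $\gamma_n$ from below for most $n$. Put $\Phi_n=\log\det(1+Q_n/\tau)$ and $\ell=1+\log(1+1/\tau)$. As $Q_{2n}=\frac12(Q_n+P^nQ_n)$ is an average of orthogonal conjugates of $Q_n$, concavity gives $\Phi_{2n}\geq\Phi_n$. So, for powers of two $n\geq n_0$, we have $D\ell/4\leq\Phi_n\leq d^4\ell$. The inequality $\tr y\geq\dim E+\log\det y$, applied to $y=A^{1/2}(\tau+Q_{n'})A^{1/2}$, gives
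$$\gamma_n\geq\tr(AQ_n)-(\Phi_n-\Phi_{n'})\geq\Phi_n/\ell-(\Phi_n-\Phi_{n'}).$$
For the last step we used $\log(1+y)\leq\ell y/(1+y)$ on $[0,1/\tau]$.

Call $n$ good if $\Phi_{n'}\geq(1-\frac1{2\ell})\Phi_n$. In that case $\gamma_n\geq\Phi_n/(2\ell)\geq D/8$. By telescoping,
$$\sum_n\log(\Phi_n/\Phi_{n/K})\leq\log_2K\cdot\log(4d^4)\leq C\log^2d,$$
and each $n$ which is not good contributes at least $1/(2\ell)$. So all but $C\log^3d$ of the powers of $2$ in $[Kn_0,Rn_0]$ are good. Since $H(Z_n)$ is nondecreasing, summing \eqref{E-incr} over the good $n$ proves the lemma.
\end{proof}

\section{Proofs of Theorem~\ref{T3}, Theorem~\ref{T1}, and Theorem~\ref{T2}}

\subsection{A growth inequality}
The following proposition is the heart of the proof. Its fifth step is modelled on the commutator arguments in the geometric proofs of Bieberbach's theorem (see \cite{Bu}).

\begin{proposition}\label{P-growth}
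Let $t>t_*$, $R\geq\exp(C\log^3d)$ and $M=Rt/t_*$. Assume that $M\leq e^{d/10}$ and $t_*\leq M^{-C}$. Then
$$\beta(Rt)\geq c\,\log R\,\sqrt{\beta(t)/\log d}\,.$$
\end{proposition}
\begin{proof}
Note that $M$ exceeds any fixed power of $d$, and that $t$ is smaller than any power of $1/M$ needed below. In particular, all the operators $\theta(g)$ in the first five steps have norm at most $2$. Choose $x_0$ such that $S=B_t(x_0)$ is dense and $\log|S|=\beta(t)$.

A \emph{frame} of a finite symmetric set $\CC\subset\Delta$ is a symmetric subset $F\subset\CC$, with $|F|\leq d^C$, such that for each $g\in\CC$ there are $c_s\in[-1,1]$ with
$$\theta(g)-1=\sum_{s\in F}c_s(\theta(s)-1),\qquad\theta(g)^{\otimes2}-1=\sum_{s\in F}c_s(\theta(s)^{\otimes2}-1).$$
Frames exist: among the pairs $(\theta(g)-1,\theta(g)^{\otimes 2}-1)$, choose a basis of their span of maximal volume, and add inverses. The notion does not depend on a base point, and $b(g)=\sum c_sb(s)$ at every point of $\mathcal X$. Fix a frame $F$ of $S$.

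For $0\leq j\leq d$, let $l_j=3N^2(d+1-j)$. Given $r_j\in\Delta\setminus\{1\}$, let $\CC_j$ be the set of products of at most two elements of the form $(r_j^{\pm1})^g$ with $g\in S^{l_j}$. It is dense by Lemma~\ref{L-conj}. Put $t_1=5l_0t$, and consider the following statement.
\begin{itemize}
\item[$(*_j)$] There are $r_j\neq1$, a frame $F_j$ of $\CC_j$, and $x\in\mathcal X$ such that
$$\mathcal E_j(x):=\frac1{|F|}\sum_{s\in F}|s|_x^2+\frac{2^j}{|F_j|}\sum_{s\in F_j}|s|_x^2\leq\Big(1+\frac jd\Big)t_1^2 .$$
\end{itemize}
Statement $(*_0)$ holds with $x=x_0$ and any $r_0\in S\setminus\{1\}$. In the first five steps we assume $(*_j)$.

\step{First} We construct a measure satisfying \eqref{E-walk}. Let $\nu$ be the mixture of the uniform measures on $F$ and $F_j$, with weights proportional to $1$ and $2^j$. By symmetry of $\nu$, the gradient of $\mathcal E_j$ is $-4(1+2^j)\int\log(ss^t)\,d\nu$. By Ekeland's variational principle, we may move $x$ so that $(*_j)$ still holds and this gradient is as small as we please. From now on, all norms refer to this point $x$. Then \eqref{E-walk} holds with
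$$\sigma=3t_12^{-j/2},\qquad J=d^C2^{j/2}.$$

\step{Second} We claim that $j<d$. Indeed, by $(*_j)$ and the frame property,
\begin{equation}\label{E-sizes}
|g|_x\leq d^Ct\quad(g\in S),\qquad|u|_x\leq d^C\sigma\quad(u\in\CC_j).
\end{equation}
Since $\CC_j$ is dense, $t_*\leq d^C\sigma$. So $2^j\leq d^CM^2<2^d$.

\step{Third} We choose an almost invariant operator $Q$. The elements of $F$ have $\nu$-mass at least $d^{-C}2^{-j}$, and those of $F_j$ at least $d^{-C}$. Let $n_0\geq J^2$ be a power of $2$ of order $d^C2^j/\tau$, with $C$ large, and put $Q=Q_{n_0}$. Lemma~\ref{L-cov} shows that $\theta_0(s)$ almost fixes $Q$ for $s\in F\cup F_j$. Replacing $\theta_0$ by $\theta$ costs at most $d^Ct$. Using the frame property and then taking products, we obtain
\begin{equation}\label{E-inv}
\|\theta(g)Q\theta(g)^t-Q\|\leq\sqrt\tau\qquad\text{for all }g\in S^{l_0}\cup\CC_j,
\end{equation}
in the operator norm. Let $\Pi$ be the spectral projection of $Q$ for $[\sqrt\tau,\infty)$, and $D$ its rank. Put $\|g\|_Q=\|(\theta(g)-1)Q^{1/2}\|$.

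\step{Fourth} Assume that $|S|>\tau^{-D^2}$. We claim that some $f\in S^2\setminus\{1\}$ satisfies $\|f\|_Q\leq20\tau^{1/4}$.

Indeed, for $g\in S$ let $y_g=\theta(g)Q^{1/2}$. Then $\|y_g(1-\Pi)\|\leq2\tau^{1/4}$, and \eqref{E-inv} gives $\|(1-\Pi)y_g\|^2\leq2\sqrt\tau$. So $y_g$ is within $4\tau^{1/4}$ of $\Pi y_g\Pi$. The latter lies in a ball of radius $2$ of a normed space of dimension $D^2$, and this ball is covered by $\tau^{-D^2}$ balls of radius $\tau^{1/4}$. Hence there are $g\neq g'$ in $S$ with $\|y_g-y_{g'}\|\leq10\tau^{1/4}$. Take $f=g^{-1}g'$.

\step{Fifth} Under the same assumption, we claim that $(*_{j+1})$ holds.

By Lemma~\ref{L-conj}, there are $g,g'\in S^{N^2}$ such that
$$w=[f,r_j^g]\neq1,\qquad r_{j+1}:=[w,w^{g'}]\neq1 .$$
Let $k\in S^{l_{j+1}}$. Then $r_{j+1}^k=[u,u']$, where $u=w^k$ and $u'=w^{g'k}$. We write $w$ in two ways:
$$w=(r_j^{-1})^{gf}\,r_j^g=f^{-1}f^{\,r_j^g}.$$
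The first expression shows that $u,u'\in\CC_j$, as $l_{j+1}+2N^2+2\leq l_j$. The second shows that $u$ and $u'$ have the form $f_1^{-1}f_1^v$, where $v\in\CC_j$ and $f_1$ is a conjugate of $f$ by an element of $S^{l_0}$. By \eqref{E-inv}, it follows that $\|u\|_Q,\|u'\|_Q\leq C\tau^{1/4}$.

For $s\in F_j$, Lemma~\ref{L-cov} gives $\xi(s)\xi(s)^t\leq d^C\Sigma\leq d^C(\tau+Q)$. Hence $\|(\theta(u)-1)\xi(s)\|\leq d^C\tau^{1/4}$. Now $b(u')$ is a combination, with coefficients in $[-1,1]$, of the vectors $b(s)=\sigma\xi(s)+\int b\,d\nu$ with $s\in F_j$. Therefore
$$\|(\theta(u)-1)b(u')\|\leq d^C\tau^{1/4}\sigma,$$
and likewise with $u$ and $u'$ exchanged. The cocycle identity gives
$$\theta(u'u)\,b([u,u'])=(\theta(u)-1)b(u')-(\theta(u')-1)b(u).$$
So every element of $\CC_{j+1}$ moves $x$ by at most $d^C\tau^{1/4}\sigma$, where $C$ does not depend on the exponent $a$ in $\tau=d^{-a}$. The second term of $\mathcal E_{j+1}(x)$ is thus at most $d^C\sqrt\tau\,t_1^2$. We now fix $a$ so large that this is at most $t_1^2/d$. The first term is at most $(1+j/d)t_1^2$, and the claim follows.

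\step{Sixth} We conclude. By the second step, $(*_d)$ is false. So there is $j$ for which $(*_j)$ holds and $|S|\leq\tau^{-D^2}$. As $|S|\geq2$, this means that $D\geq1$ and $D\geq c\sqrt{\beta(t)/\log d}$.

Let $n=n_0R'$, where $R'$ is a power of $2$ in $[R,2R)$. As $n\leq M^C$ and $\sigma\leq d^Ct$, Lemma~\ref{L-entropy} applies and gives $H(Z_n)\geq cD\log R$. It also shows that, with probability at least $1-d^{-2}$,
$$|Z_n|_x\leq4d\sigma\sqrt n\leq d^Ct\sqrt R\leq Rt .$$
The ball $B_{Rt}(x)$ contains $S$ by \eqref{E-sizes}, so it is dense. Moreover, $Z_n$ always lies in a dense ball of radius $M^Ct$, to which Lemma~\ref{L-count} applies. Hence
$$cD\log R\leq H(Z_n)\leq\log2+\beta(Rt)+d^{-2}\cdot Cd\log d,$$
which proves the proposition.
\end{proof}

\subsection{Proof of Theorem~\ref{T3}}
Let $\Ga$ carry an $(S,\eta)$-invariant probability measure, with $0<\eta\leq d^{-C}$. Propositions~\ref{P-simple} and \ref{P-displ} give a group $\Delta$ as in Subsection~2.4 with $t_*\leq d^C\sqrt\eta$. In the split case, Lemma~\ref{L-split} finishes the proof. In general, we have to show that $t_*\geq\exp(-C\sqrt d\log d)$.

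Let $C_1$ be a large constant and $s_1=C_1\sqrt d\log d$. Assume, by contradiction, that $t_*\leq e^{-C_2s_1}$, with $C_2$ large. Let $s_0=C\log^3d$, and put
$$u(s)=s^{-2}\,\beta(t_*e^s)\log d .$$
For $s_0\leq s\leq s_1$, Proposition~\ref{P-growth} applies with $t=t_*e^s$ and $R=e^s$. It gives $u(2s)\geq c\sqrt{u(s)}$, where we may assume $c\leq1$. Since $u(s_0)\geq s_0^{-2}$, induction yields
$$u(2^ks_0)\geq c^2s_0^{-2/2^k}\qquad\text{as long as }2^ks_0\leq s_1 .$$
Choose $k$ such that $s=2^ks_0$ lies in $(s_1/2,s_1]$. Then $2^k\geq\log s_0$, so $u(s)\geq c^2e^{-2}$. Hence
$$\beta(t_*e^s)\geq\frac{c^2}{4e^2}\,C_1^2\,d\log d .$$
For $C_1$ large, this contradicts Lemma~\ref{L-count}. $\square$

\subsection{Proof of Theorem~\ref{T1} and Theorem~\ref{T2}}
Clearly (i) implies (ii) and (iv). If (iii) holds, the image of $\Ga$ in $\Aff(X/Y)$ is virtually metabelian, so (i) follows from the criterion of \cite{BF} recalled in the introduction. It remains to deduce (iii) from (ii) or from (iv). Let $V=\widehat X\otimes\QQ$.

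\step{First} Let $S\subset\Ga$ be finite with $\kappa(S)<\eps_d$. We claim that $\langle S\rangle$ has virtually solvable image in $GL(W)$ for some invariant subspace $W\neq0$ of $V$.

Indeed, let $f\in L^2_0(X,\mu)$ be a unit vector moved by less than $\eps_d$ by each $s\in S$. Translations only multiply Fourier coefficients by numbers of modulus $1$. So $|\widehat f|^2$ is an $(S,2\eps_d)$-invariant probability measure on $V\setminus\{0\}$. Proposition~\ref{P-frames} gives $W$ and an $(S,16d^4\eps_d)$-invariant measure on the image of $\langle S\rangle$ in $GL(W)$. If the constant in $\eps_d$ is large enough, the claim follows from Theorem~\ref{T3}. If the image of $\langle S\rangle$ in $GL(V)$ is split, so is its image in $GL(W)$, and the same argument works with $\eps_d=d^{-C}$.

\step{Second} We claim that the same conclusion holds for $\Ga$. Under (iv), this is the first step. Assume (ii). For finite $S\subset\Ga$, let $W_S\neq0$ be the largest invariant subspace on which $\langle S\rangle$ has virtually solvable image. It decreases as $S$ grows, so it equals a fixed subspace $W\neq0$ for all large $S$. This subspace is $\Ga$-invariant, and the image of $\Ga$ in $GL(W)$ has no nonabelian free subgroup. By the Tits alternative in characteristic zero \cite{Ti}, this image is virtually solvable.

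\step{Third} Replace $W$ by an irreducible subspace. The identity component of the Zariski closure of the image of $\Ga$ in $GL(W)$ is then solvable with trivial unipotent radical. So it is a torus, and the image is virtually abelian. Let $Y\subset X$ be the annihilator of $\widehat X\cap W$. It is $\paut(\Ga)$-invariant, and it is proper because $\widehat X\cap W\neq0$. It is connected because its dual $\widehat X/(\widehat X\cap W)$ is torsion free. Since $\widehat{X/Y}=\widehat X\cap W$, the group $\paut(\Ga)$ has virtually abelian image in $\Aut(X/Y)$. $\square$

\end{document}
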